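\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Pj}{\mathbb P}
\newcommand{\hT}{\widehat T}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\cont}{\operatorname{cont}}
\newcommand{\Res}{\operatorname{Res}}

\title{Counting Singular Hypersurface Sections of Bounded Height}
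\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count the integral forms of degree $d$ and norm at most $T$ that cut
out a singular section of a fixed smooth projective variety $X$ of
dimension $m$ over $\Q$. For every $d\ge5$, their proportion is
$cT^{-m-1}$ up to a power-saving error. The constant $c$ is a value of a
height zeta function of $X$, and it is positive exactly when $X$ has a
rational point. In particular, we obtain asymptotic formulas for the
number of singular hypersurfaces of degree at least five in every
dimension, and for the number of singular plane curves of every degree
at least three. We also count rational points on the discriminant
hypersurface and find the limiting law of the singular point.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns a basic question about random integral forms: how
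often is such a form singular?

\subsection{Motivation and related work}

Let us begin with hypersurfaces in projective space. Fix $n\ge1$ and
$d\ge2$. The forms of degree $d$ in $x_0,\ldots,x_n$ make up a vector
space $V_d$ of dimension $N=\binom{n+d}{d}$. Choose a norm on $V_d(\R)$
and put
\[
 S_{n,d}(T)=\#\{F\in V_d(\Z):\|F\|\le T,\
             \nabla F\text{ has a zero in }\Pj^n(\Qb)\}.
\]
Equivalently, $S_{n,d}(T)$ counts integral zeros of the discriminant.
The discriminant is a nonzero polynomial, and a form is singular at
$(1:0:\cdots:0)$ as soon as $n+1$ of its coefficients vanish. Hence
\begin{equation}\label{eq:trivial-range}
 T^{N-n-1}\ll S_{n,d}(T)\ll T^{N-1}.
\end{equation}
The problem is to find the true order of $S_{n,d}(T)$.

For $n=1$, a singular form has a repeated factor, and the count is
elementary. For $d=2$, the problem is to count singular symmetric
matrices. Eskin and Katznelson \cite{EK} solved it, proving that
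\[
 S_{n,2}(T)\sim c_nT^{N-n-1}\log T
\]
for the Euclidean norm. Katznelson \cite{Kat} had earlier treated
singular matrices with no symmetry condition. In these problems the
singular locus is a rational linear subspace, so the geometry of numbers
applies directly.

For $n\ge2$ and $d\ge3$, the best upper bound of which we are aware
comes from dimension growth. By the work of Browning, Heath-Brown and
Salberger \cite{BHS} and of Salberger \cite{Sal}, an integral projective
variety $Z$ over $\Q$ of degree at least two has
$O_{Z,\varepsilon}(B^{\dim Z+\varepsilon})$ rational points of height at
most $B$. For the discriminant hypersurface this gives
\begin{equation}\label{eq:dimension-growth}
 S_{n,d}(T)\ll_\varepsilon T^{N-2+\varepsilon},
\end{equation}
which exceeds the lower bound in \eqref{eq:trivial-range} by a factor
$T^{n-1+\varepsilon}$. Two difficulties appear in degree at least
three. A singular point may have height as large as a high power of
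$T$, so one cannot simply sum over the possible points. It may also be
irrational, and forms with two singular points already occur in
codimension two.

More is known in other models. Let $X$ be a smooth projective variety of
dimension $m$ over a finite field. Poonen \cite{Poo} proved that the
proportion of its sections of degree $d$ that are smooth tends to
$\zeta_X(m+1)^{-1}$ as $d\to\infty$. Browning and Sawin \cite{BS}
conjectured that a hypersurface of large degree with random coefficients
$\pm1$ is smooth with probability tending to one. Ono and Swaminathan
\cite{OS} proved this conjecture, bounding the probability of a
singularity by $O_n(d^{-1/2})$. These results let the degree grow and do
not address the count for fixed $d$.

\paragraph{Our work.}
Theorem~\ref{thm:main} determines $S_{n,d}(T)$ asymptotically for all
$n$ when $d\ge5$, and for all $d\ge3$ when $n\le2$. In these cases the
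lower bound in \eqref{eq:trivial-range} is the true order. The theorem
applies to sections of any smooth projective variety over $\Q$, so it is
a sharp quantitative form of Bertini's theorem over the rationals. As in
Poonen's theorem, the answer involves a zeta function of the variety,
which is now a height zeta function.

We do not settle the cases $d\in\{3,4\}$ with $n\ge3$. For these degrees,
Theorem~\ref{thm:rational} gives the asymptotic formula only for forms
whose singular locus is finite and contains a rational point.

\subsection{Main theorems}

Let $X\subset\Pj^n$ be a smooth closed subvariety over $\Q$, of pure
dimension $m\ge1$. It need not be connected. For $z\in X(\Qb)$, let
$\hT_z\subset\Qb^{\,n+1}$ be the tangent space to the affine cone over
$X$ at a vector representing $z$. It has dimension $m+1$ and contains
that vector.

A form $F$ is \emph{singular at $z$} if $dF_z$ vanishes on $\hT_z$. By
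Euler's identity this implies $F(z)=0$. The points at which $F$ is
singular form a closed set $\Sing F\subset X$. We call $z\in\Sing F$ a
\emph{node} if a local equation of $F$ on $X$ has nondegenerate Hessian
at $z$.

Fix $d\ge3$ and a norm on $V_d(\R)$ with unit ball $\mathcal B$. Put
\[
 \rho=N-m-1,\qquad
 S_{X,d}(T)=\#\{F\in V_d(\Z):\|F\|\le T,\ \Sing F\ne\varnothing\}.
\]
For $z\in X(\Q)$, the integral forms singular at $z$ make up a lattice
$\Lambda_z$ of rank $\rho$. Define
\begin{equation}\label{eq:constant}
 c(z)=\frac{\vol\bigl(\mathcal B\cap(\Lambda_z\otimes\R)\bigr)}
           {\covol(\Lambda_z)},
 \qquad
 c_{X,d}=\sum_{z\in X(\Q)}c(z).
\end{equation}
Lemma~\ref{lem:covolume} shows that the series converges. Thus
$c_{X,d}>0$ if and only if $X(\Q)\ne\varnothing$.

\begin{theorem}\label{thm:main}
Suppose that $d\ge\min\{5,m+2\}$, or that $X=\Pj^2$ and $d=3$. There is
$\delta=\delta(X,d)>0$ such that, for every $T\ge2$,
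\begin{equation}\label{eq:main}
 S_{X,d}(T)=c_{X,d}\,T^{N-m-1}+O\bigl(T^{N-m-1-\delta}\bigr).
\end{equation}
With $O(T^{N-m-1-\delta})$ exceptions, each form counted by $S_{X,d}(T)$
has exactly one singular point, and this point is a rational node.
\end{theorem}

For rational singular points, no restriction on $d\ge3$ is needed.

\begin{theorem}\label{thm:rational}
For every $d\ge3$ there is $\delta=\delta(X,d)>0$ such that, for every
$T\ge2$,
\[
\begin{aligned}
 &\#\{F\in V_d(\Z):\|F\|\le T,\
      \Sing F\text{ is finite and meets }X(\Q)\}\\
 &\qquad=c_{X,d}\,T^{N-m-1}+O\bigl(T^{N-m-1-\delta}\bigr).
\end{aligned}
\]
\end{theorem}

The exponent $\delta$ that we obtain is small, and we have not tried to
optimize it. The constant $c_{X,d}$ is evaluated in
Section~\ref{sec:applications}.

\subsection{Idea of the proof}

Singular points of small height give the main term, by counting points
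in the lattices $\Lambda_z$. The task is to bound the contribution of a
singular closed point $P$ of large height, whose coordinates and field
of definition are both unknown.

Choose a linear form $\ell$ and expand
$F=F_0+\ell F_1+\ell^2F_2+\ell^3G$. The section of $F$ by a hyperplane
is singular whenever the hyperplane passes through a conjugate of $P$.
Hence the discriminant $D$ of this section, as a function of the
hyperplane, is divisible by the Chow form $C$ of $P$. The value of $D$
at $\ell$ depends only on $F_0$. By the divisor bound, $F_0$ therefore
leaves very few possibilities for the integer $q=C(\ell)$.

The main point is that this extends to derivatives. Those of $D$ at
$\ell$ of order at most two depend only on $F_0,F_1,F_2$, and they
determine the derivatives of $C$ modulo $q$. For a suitable $\ell$, the
derivatives of $C$ have size $O(|q|)$, so they are essentially
determined as integers. They give the first two moments of the
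conjugates of $P$, and hence the linear span of these conjugates.

Once the span is known, $G$ is confined to a set of codimension $m+1$.
This gives the expected order of magnitude. A congruence modulo $q$ on
one coefficient of $F_1$ then saves a power of the height of $P$.
Singular loci of positive dimension are handled by induction on $m$.

The separate treatment of small and large points is modelled on Poonen's
sieve \cite{Poo}. Fixing a large modulus by the divisor bound, after
some of the coefficients have been chosen, is a device that appears in
Bhargava's proof of van der Waerden's conjecture \cite{Bha}.

\subsection{Organization of the paper}

Section~\ref{sec:preliminaries} contains two dimension estimates and the
facts about heights and lattices that we need. In
Section~\ref{sec:sections}, we relate the Chow form of a singular point
to hyperplane sections. Section~\ref{sec:divisibility} proves three
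elementary divisibility estimates. These are combined in
Section~\ref{sec:large} to treat singular points of large height. The
main theorems are proved in Section~\ref{sec:proofs}, and their
consequences are given in Section~\ref{sec:applications}.

\section{Singular loci, heights, and lattices}\label{sec:preliminaries}

Implied constants may depend on $X$, $d$, the norm $\|\cdot\|$, and
$\varepsilon$ when it occurs. Geometric statements are made over
$\Qb\subset\C$. We write $|\cdot|$ for the Euclidean norm of a vector or
of the coefficients of a polynomial. We use Gelfond's inequality
\cite[Section~1.6]{BG}, by which $|fg|\asymp|f|\,|g|$ for polynomials of
bounded degree in a bounded number of variables.

\subsection{Dimension estimates}

Let $V_j$ be the space of forms of degree $j$ in $x_0,\ldots,x_n$. For a
linear form $\ell$, put $X_\ell=X\setminus\{\ell=0\}$. A form $G\in V_j$
is singular at $z\in X_\ell$ exactly when the function $G/\ell^j$ on
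$X_\ell$ vanishes at $z$ together with its differential. If $j\ge1$,
every value and differential at $z$ arise in this way. Singularity at
$z$ therefore imposes $m+1$ independent linear conditions on $V_j$. If
$\lambda$ is a linear form vanishing at $z$, every multiple of
$\lambda^2$ is singular at $z$.

We say that $s$ points \emph{impose independent conditions} on a
subspace $U\subset V_j$ if evaluation at these points maps $U$ onto
$\Qb^{\,s}$. Any $j+1$ or fewer distinct points impose independent
conditions on $V_j$, as one sees by multiplying linear forms.

\begin{lemma}\label{lem:trivial}
Let $B$ be a variety, let $Z\subset\A^M\times B$ be constructible, and
let $j\ge0$. If $b\in B$ satisfies $\dim Z_b\le j$ and $T\ge1$, then
$Z_b$ contains $O_Z(T^j)$ points of $\Z^M\cap[-T,T]^M$.
\end{lemma}

\begin{proof}
We use induction on $M$, the case $M=0$ being clear. Regard the first
coordinate $t$ as a further parameter. If $\dim Z_b\le j$, only finitely
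many slices $Z_{b,t}$ have dimension $j$. The corresponding sets of $t$
are the finite fibers of a constructible set, so their cardinalities are
bounded independently of $b$. By induction, each such slice contributes
$O(T^j)$. Each of the other $O(T)$ slices contributes $O(T^{j-1})$, and
is empty if $j=0$.
\end{proof}

The sets of forms to which we apply this lemma are defined by
first-order conditions on polynomials of bounded degree. By Chevalley's
theorem, they lie in finitely many constructible families. The resulting
bounds are therefore uniform in all parameters.

\begin{lemma}\label{lem:tangent}
Let $F_*\in V_d$, let $\ell\ne0$ be a linear form, let $0\le r\le d$,
and let $U\subset V_{d-r}$ be a subspace. Let $Z$ be the set of $G\in U$
such that $F_*+\ell^rG$ has $s$ singular points in $X_\ell$ imposing
independent conditions on $U$. Then $\dim Z\le\dim U-s$.
\end{lemma}

\begin{proof}
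Put $f_G=(F_*+\ell^rG)/\ell^d$. The tuples $(G,z_1,\ldots,z_s)$ in the
definition of $Z$ form a locally closed subset of $U\times X_\ell^s$.
Let $I$ be one of its irreducible components, with the reduced
structure, and let $Z'$ be the closure of the image of $I$ in $U$. By
generic smoothness \cite[Section~III.10]{Har}, at a general point of $I$
every tangent vector $\dot G$ of $Z'$ lifts to a tangent vector
$(\dot G,\dot z_1,\ldots,\dot z_s)$ of $I$. Differentiating the equation
$f_G(z_i)=0$ gives
\[
 (\dot G/\ell^{d-r})(z_i)+(df_G)_{z_i}(\dot z_i)=0.
\]
The second term is zero because $z_i$ is a singular point. Thus $\dot G$
vanishes at $z_1,\ldots,z_s$, and $\dim Z'\le\dim U-s$.
\end{proof}

\subsection{Heights of closed points}

Let $P$ be a closed point of $\Pj^n_\Q$ of degree $k$, and let
$z_1,\ldots,z_k$ be vectors representing its conjugates. The \emph{Chow
form} of $P$ is the primitive integral polynomial in $u_0,\ldots,u_n$
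proportional to $\prod_\sigma(u\cdot z_\sigma)$. It is unique up to
sign, it is irreducible over $\Q$, and it determines $P$. The
\emph{height} $H(P)$ is the norm $|\cdot|$ of the Chow form.

For a rational point $z$, the height $H(z)$ is the length of a primitive
integral vector representing $z$. Lemma~\ref{lem:trivial}, applied to
the cone over $X$, gives
\begin{equation}\label{eq:rational-points}
 \#\{z\in X(\Q):H(z)\le Y\}\ll Y^{m+1}\qquad(Y\ge1).
\end{equation}
For $z\in X(\Q)$, the subspace $\hT_z$ is rational. Its height is
$H(\hT_z)=\covol(\hT_z\cap\Z^{n+1})\ge1$.

\subsection{The lattice attached to a rational point}

The ratio $c(z)$ does not depend on the Euclidean structure used to
compute it. We use the Bombieri--Weyl inner product, for which the
monomials $x^\alpha$ are orthogonal with squared length $\alpha!/d!$. It
is invariant under orthogonal changes of variables, and $V_d(\Z)$ has
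covolume
\[
 \kappa=\prod_{\alpha_0+\cdots+\alpha_n=d}(\alpha!/d!)^{1/2}.
\]

\begin{lemma}\label{lem:covolume}
Let $z\in X(\Q)$ and $T,Y\ge1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have
$\covol(\Lambda_z)=\kappa\,d^{m/2}H(z)^{(d-1)(m+1)}H(\hT_z)$.
\item The sum of $c(z)$ over the points $z\in X(\Q)$ with $H(z)>Y$ is
$O(Y^{-m-1})$.
\item Uniformly in $z$,
\[
 \#\{F\in\Lambda_z:\|F\|\le T\}=c(z)T^\rho+O(T^{\rho-1}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), represent $z$ by a primitive vector $v_0$, and extend it to a
basis $v_0,\ldots,v_m$ of $\hT_z\cap\Z^{n+1}$. Put
\[
 \phi_0(F)=F(v_0),\qquad \phi_i(F)=dF_{v_0}(v_i)\quad(1\le i\le m).
\]
The $v_i$ are part of a basis of $\Z^{n+1}$. In the corresponding
coordinates, the $\phi_i$ are the coefficients of $m+1$ distinct
monomials. They therefore map $V_d(\Z)$ onto $\Z^{m+1}$ with kernel
$\Lambda_z$, and $\covol(\Lambda_z)$ is $\kappa$ times the length of
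$\phi_0\wedge\cdots\wedge\phi_m$.

This wedge product is unchanged if $v_1,\ldots,v_m$ are replaced by
their projections orthogonal to $v_0$. These projections span a
parallelepiped of volume $H(\hT_z)/H(z)$. After a rotation, we may
assume that $v_0=(H(z),0,\ldots,0)$. The functionals giving the
coefficients of $x_0^d$ and of $x_0^{d-1}x_j$, for $j\ge1$, are
orthogonal and have lengths $1$ and $\sqrt d$. The wedge product thus
has length
\[
 H(z)^d\cdot\bigl(\sqrt d\,H(z)^{d-1}\bigr)^m\cdot H(\hT_z)/H(z),
\]
which proves (i).

Since $d\ge3$, part (i) gives $c(z)\ll H(z)^{-2(m+1)}$. Part (ii)
follows from \eqref{eq:rational-points} by dyadic summation.

For (iii), choose a reduced basis $b_1,\ldots,b_\rho$ of $\Lambda_z$, so
that $\|\sum u_ib_i\|\gg\max_i|u_i|\,\|b_i\|$ for all real $u_i$; see
\cite{Cas}. We have $\|b_i\|\gg1$ because $b_i\in V_d(\Z)$. In the
coordinates $u_i$, the condition $\|F\|\le T$ therefore defines a convex
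set of volume $c(z)T^\rho$ inside a cube of side $O(T)$. By Davenport's
principle \cite{Dav}, the number of integral points in such a set
differs from its volume by $O(T^{\rho-1})$.
\end{proof}

\section{Hyperplane sections and Chow forms}\label{sec:sections}

\subsection{Expansion along a hyperplane}

Write $x'=(x_1,\ldots,x_n)$, and let $U_j$ be the space of forms of
degree $j$ in $x'$. For $a\in\A^n$, put $\ell_a=x_0-a\cdot x'$. Every
$F\in V_d$ has a unique expansion
\[
 F=\sum_{j=0}^d\ell_a^{\,j}F_j^a,\qquad F_j^a\in U_{d-j}.
\]
The coefficients of $F_j^a$ are integral polynomials in $a$ and the
coefficients of $F$. In particular, $F_j^a$ is integral when $F$ and $a$
are. Setting $x_0=(a+b)\cdot x'$ gives
\begin{equation}\label{eq:shift}
 F_0^{a+b}=\sum_{j=0}^d(b\cdot x')^jF_j^a.
\end{equation}
At a point $z$ with $\ell_a(z)=0$, we have
\begin{equation}\label{eq:differential}
 F(z)=F_0^a(z),\qquad dF_z=(dF_0^a)_z+F_1^a(z)\,d\ell_a.
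\end{equation}

Call $z\in X$ a \emph{point of tangency} of $F$ and $\ell$ if
$F(z)=\ell(z)=0$ and the differentials $dF_z$, $d\ell$ are linearly
dependent on $\hT_z$. Define
\begin{align*}
 E_0&=\{(f,a)\in U_d\times\A^n:
       f\text{ and }\ell_a\text{ have a point of tangency}\},\\
 E_1&=\{(f,g,a)\in U_d\times U_{d-1}\times\A^n:
       \Sing(f+\ell_ag)\text{ meets }\{\ell_a=0\}\}.
\end{align*}
These sets are closed and defined over $\Q$, because $X$ is smooth and
projective. Fix finite sets $\mathcal D$ and $\mathcal Q$ of integral
polynomials whose common zero sets are $E_0$ and $E_1$, respectively. By
\eqref{eq:differential},
\begin{align*}
 (F_0^a,a)\in E_0
   &\iff F\text{ and }\ell_a\text{ have a point of tangency},\\
 (F_0^a,F_1^a,a)\in E_1
   &\iff \Sing F\text{ meets }\{\ell_a=0\}.
\end{align*}

Let $P\ne(1:0:\cdots:0)$ be a closed point of degree $k$ with conjugates
$z_1,\ldots,z_k$. Evaluating its Chow form at $(1,-a_1,\ldots,-a_n)$
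gives a polynomial $C_P\in\Z[a]$ proportional to
$\prod_\sigma\ell_a(z_\sigma)$. It is primitive, irreducible over $\Q$,
and of degree $k$. It determines $P$, and $|C_P|=H(P)$.

\begin{proposition}\label{prop:auxiliary}
Let $F\in V_d(\Z)$ have finite singular locus, and let
$P\ne(1:0:\cdots:0)$ be a closed point of $\Sing F$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For some $D\in\mathcal D$, the polynomial $D_F(a)=D(F_0^a,a)$ is
nonzero and divisible by $C_P$ in $\Z[a]$. In particular, $\deg P$ is at
most a constant $k_0=k_0(X,d)\ge1$.
\item There are $Q\in\mathcal Q$ and a monomial $\mu=x_i^{d-1}$, with
$1\le i\le n$, such that in the expansion
\[
 Q(F_0^a,F_1^a+s\mu,a)=\sum_jQ_j(a)s^j
\]
the polynomial $C_P$ divides $Q_0$ but does not divide every $Q_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
The set $X'=(X\cap\{F=0\})\setminus\Sing F$ is smooth. We use Bertini's
theorem in the following form \cite[Section~III.10]{Har}: in
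characteristic zero, a general member of a linear system on a smooth
variety is smooth away from the base locus.

For (i), a general hyperplane avoids the finite set $\Sing F$ and is
transverse to $X'$. It then has no point of tangency with $F$, so
$D_F\ne0$ for some $D\in\mathcal D$. If $\ell_a(z_\sigma)=0$, then
$z_\sigma$ is a point of tangency and $D_F(a)=0$. Hence each of the
distinct linear factors of $C_P$ divides $D_F$. By Gauss's lemma,
$C_P$ divides $D_F$ in $\Z[a]$. The degree of $D_F$ is bounded in terms
of $\mathcal D$ and $d$, which bounds $\deg P$.

For (ii), choose $i\ge1$ such that the $i$th coordinate of $z_1$ is
nonzero, and put $\mu=x_i^{d-1}$. A general hyperplane through $z_1$ has
the form $\ell_a=0$. It avoids the other points of $\Sing F$. It is
transverse to $X'$, since $z_1\notin X'$. It does not contain
$\hT_{z_1}$, since $m\ge1$. For such an $a$, the only point of tangency
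of $F$ and $\ell_a$ is $z_1$.

Suppose that $F+\ell_a\mu$ is singular at a point $z$ with
$\ell_a(z)=0$. Then $F(z)=0$, and $dF_z+\mu(z)\,d\ell_a$ vanishes on
$\hT_z$. So $z$ is a point of tangency, and $z=z_1$. It follows that
$\mu(z_1)\,d\ell_a$ vanishes on $\hT_{z_1}$, which is false. Therefore
\[
 (F_0^a,F_1^a+\mu,a)\notin E_1.
\]
Choose $Q\in\mathcal Q$ that is nonzero at this point. Then
$\sum_jQ_j(a)\ne0$ while $C_P(a)=0$, so some $Q_j$ is not divisible by
$C_P$. Finally, $Q_0$ vanishes on each hyperplane
$\{a:\ell_a(z_\sigma)=0\}$, so $C_P$ divides $Q_0$.
\end{proof}

\subsection{Recovering the span of a closed point}

The next lemma is a version of the known fact that the polar map of an
essential hyperplane arrangement is dominant; see Dimca and Papadima
\cite{DP}. We include a direct proof.

\begin{lemma}\label{lem:span}
Let $P\ne(1:0:\cdots:0)$ be a closed point of degree $k$, and let
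$W\subset\Qb^{\,n+1}$ be the span of its conjugates. There is a nonzero
polynomial $\Phi_P\in\Qb[a]$ of degree at most $2k^2$ with the following
property. If $C_P(a)\Phi_P(a)\ne0$, then $W$ is determined by $k$, $a$,
and the derivatives of $C_P$ at $a$ of order at most two.
\end{lemma}

\begin{proof}
Assume that $C_P(a)\ne0$, and write
\[
 y_\sigma=z_\sigma/\ell_a(z_\sigma)=(1+a\cdot y'_\sigma,\ y'_\sigma).
\]
From $C_P(a+b)=C_P(a)\prod_\sigma(1-b\cdot y'_\sigma)$, we obtain
\[
 \sum_\sigma y'_\sigma=-\nabla\log C_P(a),\qquad
 \sum_\sigma y'_\sigma(y'_\sigma)^{\mathsf T}=-\nabla^2\log C_P(a).
\]
The given data thus determine the matrix
$M=\sum_\sigma y_\sigma y_\sigma^{\mathsf T}$. It suffices to arrange
that its column space is $W$.

Choose a basis $e_1,\ldots,e_w$ of $W$ from among the $z_\sigma$, and
let $c_\sigma\in\Qb^{\,w}$ be the coordinate vector of $z_\sigma$. For a
linear form $\ell$, put
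\[
 M'(\ell)=\sum_\sigma\frac{c_\sigma c_\sigma^{\mathsf T}}{\ell(z_\sigma)^2},
 \qquad
 \Psi(\ell)=\det M'(\ell)\prod_\sigma\ell(z_\sigma)^{2w}.
\]
Then $\Psi$ is a homogeneous polynomial in $\ell$ of degree at most
$2k^2$. If $\Psi(\ell_a)\ne0$, the column space of $M$ is $W$. We may
therefore take $\Phi_P(a)=\Psi(\ell_a)$, provided that $\Psi\ne0$.

To see this, take $\ell$ with $\ell(e_j)=t^j$ and let $t\to\infty$. Let
$j(\sigma)$ be the largest index $j$ with $c_{\sigma,j}\ne0$. In the
basis $(t^{-j}e_j)_j$, the coordinate vector of $z_\sigma/\ell(z_\sigma)$
tends to the $j(\sigma)$th standard basis vector. The matrix
corresponding to $M'(\ell)$ in this basis tends to the diagonal matrix
with entries $\#\{\sigma:j(\sigma)=j\}$. These entries are positive,
since each $e_j$ is one of the $z_\sigma$. Hence $\det M'(\ell)\ne0$ for
large $t$.
\end{proof}

\section{Divisibility estimates}\label{sec:divisibility}

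Write $\cont(\pi)$ for the greatest common divisor of the coefficients
of an integral polynomial $\pi$. Suppose that $\pi\in\Z[s]$ has degree at
most $J$ and that $s_0,\ldots,s_J$ are distinct integers. Cramer's rule
gives
\begin{equation}\label{eq:vandermonde}
 \gcd\bigl(\pi(s_0),\ldots,\pi(s_J)\bigr)\ \Big|\
 \cont(\pi)\prod_{i<j}(s_j-s_i).
\end{equation}

\subsection{Choice of a hyperplane}

\begin{lemma}\label{lem:selection}
Let $\Delta\ge1$ be an integer and let $\varepsilon>0$. There are a
finite set $\mathcal A\subset\Z^n$ and a constant $K\ge1$, depending
only on $n,\Delta,\varepsilon$, with the following property.

Let $T\ge2$, and let $C,R\in\Z[a]$ and $\Phi\in\Qb[a]$ be nonzero
polynomials of degree at most $\Delta$. Suppose that $C$ is primitive
and nonconstant, that $C$ and $R$ are coprime in $\Q[a]$, and that
$|C|,|R|\le T^\Delta$. Then some $a\in\mathcal A$ satisfies
\[
 R(a)\Phi(a)\ne0,\qquad |C(a)|\ge|C|/K,\qquad
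 \gcd\bigl(C(a),R(a)\bigr)\le KT^\varepsilon.
\]
\end{lemma}

\begin{proof}
We first restrict to a curve. Put $B=\Delta+1$, $J=B^n$, and
$\gamma(s)=(s,s^B,\ldots,s^{B^{n-1}})$. Substituting $\gamma(s)$ sends
distinct monomials of degree at most $\Delta$ to distinct powers of $s$,
with exponents less than $J$. For a nonzero polynomial $f$ of degree at
most $\Delta$, write $f_b(s)=f(b+\gamma(s))$. The nonzero coefficients
of $f_b$ are those of the translate $f(b+\cdot)$. Translation replaces a
monomial by itself plus multiples of its proper divisors, so the leading
term of $f_b$ is independent of $b$.

It follows that $\Res_s(C_b,R_b)$ is a polynomial in $b$, of degree at
most $2J\Delta$, that vanishes exactly when $C_b$ and $R_b$ have a
common root. Such a point $b$ has the form $u-\gamma(s)$ with
$C(u)=R(u)=0$. By coprimality, these points form a set of dimension at
most $n-1$. The resultant is therefore not identically zero, and we can
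choose $b\in\{0,\ldots,(2J+1)\Delta\}^n$ with
\[
 \omega:=\Res_s(C_b,R_b)\ne0,\qquad\Phi(b)\ne0.
\]
The polynomial $C_b$ is primitive and $|C_b|\asymp|C|$. The integer
$\omega$ lies in the ideal $(C_b,R_b)$ of $\Z[s]$, and
$\log|\omega|\ll\log T$. These implied constants depend only on $n$ and
$\Delta$.

Let $L>J$ be an integer, and consider $s\in\{1,\ldots,L\}$. At most $2J$
of these values satisfy $R_b(s)\Phi_b(s)=0$. By Lagrange interpolation,
if $K$ is large in terms of $L,n,\Delta$, at most $J$ of them satisfy
$|C_b(s)|<|C|/K$.

Let $\Pi$ be the product of the absolute values of the Vandermonde
determinants of all $(J+1)$-element subsets of $\{1,\ldots,L\}$. Put
\[
 g_s=\gcd\bigl(C_b(s),\omega\bigr),\qquad g_s'=g_s/\gcd(g_s,\Pi).
\]
If a prime $p$ divides $g_s'$, then $v_p(C_b(s))>v_p(\Pi)$. For each
$p$, this happens for at most $J$ values of $s$, by
\eqref{eq:vandermonde}. Hence $\prod_sg_s'$ divides $\omega^J$. The
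number of $s$ with $g_s'>T^\varepsilon$ is thus
$O_{n,\Delta}(1/\varepsilon)$, independently of $L$. For the other
values of $s$,
\[
 \gcd\bigl(C_b(s),R_b(s)\bigr)\le g_s\le\Pi\,T^\varepsilon.
\]

We have excluded $O_{n,\Delta}(1+1/\varepsilon)$ values of $s$ in all.
Choose $L$ larger than this number, and then choose $K\ge\Pi$ as above.
The lemma holds with $\mathcal A$ equal to the set of all points
$b+\gamma(s)$ with $b$ and $s$ in the stated ranges.
\end{proof}

\subsection{Congruences and derivatives}

The following bound is standard. Sharper estimates are given by Konyagin
and Steger \cite{KS}.

\begin{lemma}\label{lem:congruence}
Let $\pi\in\Z[s]$ have degree at most $J$, where $J\ge1$, and let
$q\ne0$ be an integer. Put $q'=|q|/\gcd(q,\cont(\pi))$ and
$\theta=2/(J(J+1))$. For $M\ge1$,
\[
 \#\{t\in\Z:|t|\le M,\ q\mid\pi(t)\}\ll_J1+M(q')^{-\theta}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:vandermonde}, the Vandermonde determinant of any $J+1$
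distinct solutions is a nonzero multiple of $q'$. It is a product of
$1/\theta$ differences. A half-open interval of length $(q')^\theta$
therefore contains at most $J$ solutions.
\end{proof}

The next lemma recovers the derivatives of a factor from those of a
product.

\begin{lemma}\label{lem:jets}
Fix $a\in\Z^n$, integers $e,r\ge1$ and $q\ne0$, and real numbers
$K,M\ge1$. Consider the pairs $C,R\in\Z[a_1,\ldots,a_n]$ such that
\[
 C(a)=q,\qquad\gcd(q,R(a))\le M,\qquad
 |\partial^\alpha C(a)|\le K|q|\quad(|\alpha|<r),
\]
and such that the derivatives of $C^eR$ at $a$ of order less than $r$
have prescribed values. Here $|\alpha|$ denotes the order of the
multi-index $\alpha$. As $(C,R)$ varies, the tuple
$(\partial^\alpha C(a))_{|\alpha|<r}$ takes at most
$(3KeM)^{\binom{n+r-1}{n}}$ values.
\end{lemma}

\begin{proof}
The value $R(a)$ is determined by $q^eR(a)$. We choose the remaining
derivatives of $C$ and $R$ by increasing order. For $0<|\alpha|<r$, the
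Leibniz rule gives
\[
 \partial^\alpha(C^eR)(a)
 =eq^{e-1}R(a)\,\partial^\alpha C(a)+q^e\,\partial^\alpha R(a)+L_\alpha,
\]
where $L_\alpha$ involves only derivatives of $C$ and $R$ of lower
order. Once those have been chosen, $eR(a)\,\partial^\alpha C(a)$ is
determined modulo $q$. So $\partial^\alpha C(a)$ lies in one residue
class modulo $|q|/\gcd(q,eR(a))$, and this modulus is at least
$|q|/(eM)$. This leaves at most $2KeM+1$ possibilities for
$\partial^\alpha C(a)$. Each of them determines $\partial^\alpha R(a)$.
\end{proof}

\section{Singular points of large height}\label{sec:large}

Call a closed point $P$ of $X$ \emph{admissible} if at least one of the
following conditions holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\deg P\le\min\{2,d-2\}$;
\item $d\ge5$;
\item some $m+1$ conjugates of $P$ impose independent conditions on
$V_{d-2}$.
\end{enumerate}
Every rational point satisfies (a).

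\begin{proposition}\label{prop:large}
There is $\theta=\theta(X,d)\in(0,1]$ with the following property. Let
$\varepsilon>0$, $T\ge2$, and $1\le Y\le T$. The number of
$F\in V_d(\Z)$ with $\|F\|\le T$ whose singular locus is finite and
contains an admissible closed point of height greater than $Y$ is
\[
 O\bigl(T^{\rho+\varepsilon}Y^{-\theta}\bigr).
\]
\end{proposition}

\begin{proof}
For each such $F$, choose an admissible point $P\in\Sing F$ with
$H(P)>Y$. Then $P\ne(1:0:\cdots:0)$. Put $C=C_P$ and $k=\deg P$. Take
$D$, $Q$, and $\mu$ from Proposition~\ref{prop:auxiliary}, and choose an
index $j$ with $C\nmid Q_j$. Write
\[
 D_F=C^eR,\qquad e\ge1,\quad R\in\Z[a],\quad C\nmid R.
\]
The polynomials $D_F$ and $Q_j$ have degree $O(1)$ and norm $T^{O(1)}$.
By Gelfond's inequality, so do $C$ and $R$. Since $C$ is irreducible, it
is coprime to $RQ_j$.

Apply Lemma~\ref{lem:selection} to $C$, $RQ_j$, and the polynomial
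$\Phi_P$ of Lemma~\ref{lem:span}, with $\Delta$ depending only on $X$,
$d$, and the norm. We obtain a point $a$, in a finite set independent of
$F$ and $T$, such that the integer $q=C(a)$ satisfies
\begin{equation}\label{eq:good-hyperplane}
 R(a)Q_j(a)\Phi_P(a)\ne0,\qquad
 |q|\gg|C|>Y,\qquad
 \gcd\bigl(q,R(a)Q_j(a)\bigr)\ll T^\varepsilon.
\end{equation}
There are $O(1)$ possibilities for $a,D,Q,\mu,e,k$, and for a choice of
a condition (a), (b), or (c) satisfied by $P$. We fix all of these. Put
$\ell=\ell_a$ and
\[
 r=\begin{cases}
 k+1&\text{in case (a)},\\
 3&\text{in case (b)},\\
 2&\text{in case (c)}.
 \end{cases}
\]
Thus $r\in\{2,3\}$ and $r\le d-1$. Write
\[
 F=F_*+\ell^rG,\qquad F_*=\sum_{i<r}\ell^iF_i^a,\qquad
 G\in V_{d-r}(\Z).
\]
All coefficients of the $F_i^a$ and of $G$ are $O(T)$. Since $q\ne0$,
the conjugates of $P$ lie in $X_\ell$. We now count in four steps.

\emph{Step 1: the form $F_0^a$ and the integer $q$.}
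There are $O(T^{\dim U_d})$ choices of $F_0^a$. This form determines
\[
 D(F_0^a,a)=q^eR(a),
\]
which is a nonzero integer of size $T^{O(1)}$. By the divisor bound,
there are $O(T^\varepsilon)$ choices of $q$.

\emph{Step 2: the remaining terms of $F_*$.}
Write $F_1^a=g+t\mu$, where the monomial $\mu$ does not occur in $g$.
There are $O(T^{\dim U_{d-1}-1})$ choices of $g$. The data chosen so far
determine the polynomial
\[
 \pi(s)=Q(F_0^a,\,g+s\mu,\,a)\in\Z[s].
\]
Its degree is at most a constant $J=J(X,d)\ge1$, and
$\pi(t+s)=\sum_iQ_i(a)s^i$. As $C$ divides $Q_0$, we have $q\mid\pi(t)$.
Translation by an integer preserves the content, so $\cont(\pi)$ divides
$Q_j(a)$. By \eqref{eq:good-hyperplane},
\[
 |q|/\gcd(q,\cont(\pi))\gg YT^{-\varepsilon}.
\]
Put $\theta=2/(J(J+1))$. Since $Y\le T$, Lemma~\ref{lem:congruence}
leaves $O(T^{1+\varepsilon}Y^{-\theta})$ choices of $t$. If $r=3$, we
also choose $F_2^a$, in $O(T^{\dim U_{d-2}})$ ways. Altogether, the
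number of pairs $(F_*,q)$ is
\begin{equation}\label{eq:first-count}
 O\bigl(T^{N-\dim V_{d-r}+2\varepsilon}\,Y^{-\theta}\bigr).
\end{equation}

\emph{Step 3: the derivatives of $C$.}
By \eqref{eq:shift},
\[
 D_F(a+b)=D\Bigl(\sum_i(b\cdot x')^iF_i^a,\ a+b\Bigr).
\]
The forms $F_i^a$ with $i\ge r$ affect only terms of degree at least $r$
in $b$. Hence $F_*$ determines the derivatives of $D_F=C^eR$ at $a$ of
order less than $r$. By \eqref{eq:good-hyperplane}, we have
$\gcd(q,R(a))\ll T^\varepsilon$, and every derivative of $C$ at $a$ is
$O(|C|)=O(|q|)$. Lemma~\ref{lem:jets} now leaves
$O(T^{\binom{n+2}{2}\varepsilon})$ choices for the derivatives of $C$ at
$a$ of order less than $r$.

\emph{Step 4: the form $G$.}
We claim that the data chosen so far confine $G$ to a set of dimension
at most $\dim V_{d-r}-m-1$.

In case (a), the polynomial $C$ has degree $r-1$, so Step 3 determines
$C$ and hence $P$. Singularity at one conjugate of $P$ imposes $m+1$
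independent affine conditions on $G$, because $d-r\ge1$.

In case (c), the claim is Lemma~\ref{lem:tangent} with $U=V_{d-2}$ and
$s=m+1$.

In case (b), Step 3 and Lemma~\ref{lem:span} determine the span $W$ of
the conjugates of $P$. Put $w=\dim W$. Then $G$ belongs to the set $Z$
of forms in $V_{d-3}$ for which $F_*+\ell^3G$ is singular at $w$
linearly independent points $z_1,\ldots,z_w$ of $X_\ell\cap\Pj(W)$.

First fix $z_1$. The forms $G$ for which $F_*+\ell^3G$ is singular at
$z_1$ make up a coset of the subspace $U\subset V_{d-3}$ of forms
singular at $z_1$. This subspace has codimension $m+1$. Given
$z_2,\ldots,z_w$, choose linear forms $\lambda_1,\ldots,\lambda_w$ dual
to $z_1,\ldots,z_w$. The forms
\[
 \lambda_i^2\,\ell^{\,d-5}\qquad(2\le i\le w)
\]
belong to $U$. They show that $z_2,\ldots,z_w$ impose independent
conditions on $U$. By Lemma~\ref{lem:tangent}, applied after absorbing a
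coset representative into $F_*$, the possible $G$ for this $z_1$ form a
set of dimension at most
\[
 \dim V_{d-3}-(m+1)-(w-1).
\]
The point $z_1$ varies in a subset of $\Pj(W)$, which has dimension
$w-1$. Hence $\dim Z\le\dim V_{d-3}-m-1$, and the claim follows.

By Lemma~\ref{lem:trivial}, there are $O(T^{\dim V_{d-r}-m-1})$ choices
of $G$, uniformly in the earlier data. Multiplying this by
\eqref{eq:first-count} and by the number of choices in Step 3 gives
$O(T^{\rho+O(\varepsilon)}Y^{-\theta})$. It remains only to rescale
$\varepsilon$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Singular points of small height}

Let $k_0$ be as in Proposition~\ref{prop:auxiliary}, and put
$A=\binom{n+k_0}{n}\ge m+1$. For $\Omega\subset X(\Q)$, let
$\mathcal N_\Omega(T,Y)$ be the set of $F\in V_d(\Z)$ with $\|F\|\le T$
whose singular locus is a single node $z$, with $z\in\Omega$ and
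$H(z)\le Y$. When $\Omega=X(\Q)$, we omit the subscript.

\begin{proposition}\label{prop:small}
Let $T\ge2$ and $1\le Y\le T$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Uniformly in $\Omega$,
\[
 \#\mathcal N_\Omega(T,Y)=T^\rho\sum_{z\in\Omega}c(z)
   +O\bigl(Y^{m+1}T^{\rho-1}+T^\rho Y^{-m-1}\bigr).
\]
\item Consider the forms $F\in V_d(\Z)$ with $\|F\|\le T$ whose singular
locus is finite and contains a closed point of height at most $Y$. All
but $O(Y^AT^{\rho-1})$ of them lie in $\mathcal N(T,Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $z\in X(\Q)$. The space $\Lambda_z\otimes\Qb$ contains every form
$\lambda\lambda'G$ in which $\lambda,\lambda'$ are linear forms
vanishing at $z$ and $G\in V_{d-2}$. Its only base point on $X$ is
therefore $z$, and every Hessian at $z$ occurs. By Bertini's theorem,
its general member has a node at $z$ and no other singular point. The
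remaining members form a constructible set of dimension at most
$\rho-1$. By Lemma~\ref{lem:trivial}, this set contains $O(T^{\rho-1})$
integral forms of norm at most $T$, uniformly in $z$.

Part (i) now follows by summing Lemma~\ref{lem:covolume}(iii) over the
$z\in\Omega$ with $H(z)\le Y$, using \eqref{eq:rational-points} and
Lemma~\ref{lem:covolume}(ii). The same argument proves (ii) for the
forms with a rational singular point of height at most $Y$.

It remains to consider a singular closed point $P$ with $\deg P\ge2$ and
$H(P)\le Y$. By Proposition~\ref{prop:auxiliary}, $\deg P\le k_0$. The
Chow form of $P$ has at most $A$ coefficients, so there are $O(Y^A)$
possible points $P$. Let $z_1,z_2$ be two conjugates of $P$, and choose
a linear form $\lambda$ with $\lambda(z_1)=0$ and $\lambda(z_2)\ne0$.
Then $\lambda^d$ is singular at $z_1$ and nonzero at $z_2$. The forms
singular at $P$ thus lie in a linear space of dimension $\rho-1$, and
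each $P$ contributes $O(T^{\rho-1})$.
\end{proof}

For the rest of the paper, set
\begin{equation}\label{eq:parameters}
 Y=T^{1/(2A)},\qquad \delta=\frac{\theta}{4A},
\end{equation}
and take $\varepsilon=\delta$ in Proposition~\ref{prop:large}. The bound
in that proposition and all error terms in Proposition~\ref{prop:small}
are then $O(T^{\rho-\delta})$.

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Every form in $\mathcal N(T,Y)$ is counted in the theorem. Any other
form counted there has finite singular locus and a rational singular
point $z$, which is admissible. The number of these other forms is
$O(T^{\rho-\delta})$, by Proposition~\ref{prop:large} when $H(z)>Y$ and
by Proposition~\ref{prop:small}(ii) when $H(z)\le Y$. The result follows
from Proposition~\ref{prop:small}(i).
\end{proof}

\subsection{Arbitrary singular loci}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:small}(i), it suffices to show that only
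$O(T^{\rho-\delta})$ singular forms of norm at most $T$ lie outside
$\mathcal N(T,Y)$. We use induction on $m$.

\emph{Finite singular loci.}
Suppose first that $d\ge\min\{5,m+2\}$. We check that every closed point
$P$ is admissible. This is clear if $d\ge5$. Otherwise $m+2\le d\le4$.
If $\deg P\le d-2$, then (a) holds. If $\deg P\ge d-1$, any $m+1\le d-1$
conjugates impose independent conditions on $V_{d-2}$, so (c) holds.
Propositions~\ref{prop:large} and~\ref{prop:small}(ii) now give the
required bound for the forms with finite singular locus.

Next let $X=\Pj^2$ and $d=3$, so that $\rho=7$. Let $P$ be a closed
point of the finite set $\Sing F$. If $\deg P=1$, then $P$ is
admissible. If $\deg P\ge3$, its conjugates are not collinear. Indeed,
the partial derivatives of $F$ are quadrics and would otherwise vanish
on a whole line. So (c) holds, and $P$ is again admissible.

If $\deg P=2$, the rational line through $P$ meets the cubic with
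multiplicity at least four, and is therefore a component. Thus
$F=\lambda G$, with $\lambda$ a primitive integral linear form and $G$ a
nonzero integral quadratic form. Gelfond's inequality gives
$|\lambda|\,|G|\ll T$. The number of such $F$ is
\[
 \ll\sum_{0<|\lambda|\ll T}(T/|\lambda|)^6\ll T^6=T^{\rho-1}.
\]
The other forms with finite singular locus are handled by the same two
propositions as before.

\emph{Infinite singular loci.}
By Bertini's theorem, we can fix $n+1$ points $a\in\Z^n$ such that the
forms $\ell_a$ are linearly independent and each
$X_a=X\cap\{\ell_a=0\}$ is smooth of pure dimension $m-1$. We regard
$X_a$ as a subvariety of $\Pj^{n-1}$ with coordinates $x'$.

The number of $f\in U_d(\Z)$ of norm $O(T)$ that are singular at some
point of $X_a$ is
\begin{equation}\label{eq:induction}
 O\bigl(T^{\dim U_d-m}\bigr).
\end{equation}
For $m=1$, this holds because $f$ must vanish at one of finitely many
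points. For $m\ge2$, it follows from the induction hypothesis, since
$d\ge\min\{5,m+1\}$ in every case of the theorem.

Suppose now that $\Sing F$ contains an irreducible curve $\Gamma$. One
of our $n+1$ hyperplanes $\ell_a=0$ does not contain $\Gamma$. Write
$F=F_0^a+\ell_aG$ with $G\in V_{d-1}(\Z)$. The curve $\Gamma$ meets this
hyperplane, and by \eqref{eq:differential} the form $F_0^a$ is singular
on $X_a$ at any point of the intersection. So \eqref{eq:induction}
bounds the number of choices of $F_0^a$.

Moreover, $F$ has two distinct singular points in $X_{\ell_a}$, and they
impose independent conditions on $V_{d-1}$. By Lemmas~\ref{lem:tangent}
and~\ref{lem:trivial}, there are $O(T^{\dim V_{d-1}-2})$ choices of $G$
for each $F_0^a$. Since $\dim U_d+\dim V_{d-1}=N$, the number of forms
with infinite singular locus is $O(T^{N-m-2})=O(T^{\rho-1})$. This
completes the induction.
\end{proof}

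\section{Applications}\label{sec:applications}

\subsection{The leading constant and singular hypersurfaces}

In this subsection, $\|\cdot\|$ is the Bombieri--Weyl norm. Let
$\mathrm v_\rho$ be the volume of the Euclidean unit ball in $\R^\rho$.
Lemma~\ref{lem:covolume}(i) gives
\begin{equation}\label{eq:explicit}
 c_{X,d}=\frac{\mathrm v_\rho}{\kappa\,d^{m/2}}
 \sum_{z\in X(\Q)}\frac1{H(z)^{(d-1)(m+1)}H(\hT_z)}.
\end{equation}
The denominator in the sum is a height for the line bundle
$\omega_X\otimes\mathcal O(d(m+1))$, the determinant of the bundle of
first jets of $\mathcal O(d)$. The sum is thus the value at $1$ of the
corresponding height zeta function.

\begin{corollary}\label{cor:hypersurfaces}
Suppose that $d\ge5$, or that $n\le2$ and $d\ge3$. Put $s=(d-1)(n+1)$.
For $T\ge2$,
\[
 S_{n,d}(T)=\frac{\mathrm v_{N-n-1}}{2\kappa\,d^{n/2}\zeta(s)}
 \Biggl(\,\sum_{0\ne v\in\Z^{n+1}}|v|^{-s}\Biggr)T^{N-n-1}
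 +O\bigl(T^{N-n-1-\delta}\bigr).
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} and \eqref{eq:explicit} to $X=\Pj^n$, for
which $H(\hT_z)=1$. Every nonzero integral vector is uniquely a positive
integral multiple of a primitive vector, and each rational point has two
primitive representatives.
\end{proof}

For plane cubics, we have $\kappa=1/(27\sqrt6)$ and
$\mathrm v_7=16\pi^3/105$. Hence
\[
 S_{2,3}(T)=\frac{648\sqrt6}{\pi^3}
 \Biggl(\,\sum_{0\ne v\in\Z^3}|v|^{-6}\Biggr)T^7+O(T^{7-\delta}),
\]
whereas \eqref{eq:dimension-growth} gives $O(T^{8+\varepsilon})$.

\subsection{Rational points on the discriminant}

We return to an arbitrary norm. The height of a rational point of
$\Pj(V_d)$ is the norm of a primitive integral form representing it.

\begin{corollary}\label{cor:discriminant}
For $n$ and $d$ as in Corollary~\ref{cor:hypersurfaces} and $B\ge2$, the
discriminant hypersurface in $\Pj(V_d)$ has
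\[
 \frac{c_{\Pj^n,d}}{2\zeta(N-n-1)}B^{N-n-1}
 +O\bigl(B^{N-n-1-\delta}\bigr)
\]
rational points of height at most $B$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, the number of nonzero singular forms of norm
at most $T$ is $c_{\Pj^n,d}T^\rho+O(T^{\rho-\delta})$. This estimate
holds for all $T>0$, since there are no such forms when $T$ is small. We
have $\rho\ge2$ and $\delta<1$, so the error terms are summable under
M\"obius inversion. Each rational point is represented by two primitive
forms.
\end{proof}

\subsection{The distribution of the singular point}

\begin{corollary}\label{cor:distribution}
Let $X$ and $d$ be as in Theorem~\ref{thm:main}, and suppose that
$X(\Q)\ne\varnothing$. Choose $F$ uniformly among the forms counted by
$S_{X,d}(T)$. Uniformly in $\Omega\subset X(\Q)$, the probability that
$\Sing F$ is a single point of $\Omega$ is
\[
 \frac1{c_{X,d}}\sum_{z\in\Omega}c(z)+O(T^{-\delta}).
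\]
\end{corollary}

\begin{proof}
Take $Y$ as in \eqref{eq:parameters}. The proof of
Theorem~\ref{thm:main} shows that all but $O(T^{\rho-\delta})$ of the
singular forms lie in $\mathcal N(T,Y)$. Those among them whose singular
point belongs to $\Omega$ are counted by
Proposition~\ref{prop:small}(i). Dividing by \eqref{eq:main} gives the
result.
\end{proof}

Thus the singular point of a random singular section does not escape to
large height as $T\to\infty$. For $X=\Pj^n$ and the Bombieri--Weyl norm,
its limiting law gives each $z\in\Pj^n(\Q)$ a mass proportional to
$H(z)^{-(d-1)(n+1)}$.

\begin{thebibliography}{BHS06}
\small

\bibitem[BG06]{BG}
E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}.
New Mathematical Monographs, vol.~4. Cambridge University Press,
Cambridge, 2006.

\bibitem[Bha25]{Bha}
M. Bhargava, Galois groups of random integer polynomials and van der
Waerden's conjecture. \emph{Ann. of Math. (2)} \textbf{201} (2025),
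339--377.

\bibitem[BHS06]{BHS}
T.~D. Browning, D.~R. Heath-Brown and P. Salberger, Counting rational
points on algebraic varieties. \emph{Duke Math. J.} \textbf{132} (2006),
545--578.

\bibitem[BS25]{BS}
T. Browning and W. Sawin, Random Diophantine equations of large degree.
Preprint (2025), arXiv:2510.26191.

\bibitem[Cas97]{Cas}
J.~W.~S. Cassels, \emph{An introduction to the geometry of numbers}.
Classics in Mathematics. Springer, Berlin, 1997.

\bibitem[Dav51]{Dav}
H. Davenport, On a principle of Lipschitz. \emph{J. London Math. Soc.}
\textbf{26} (1951), 179--183.

\bibitem[DP03]{DP}
A. Dimca and S. Papadima, Hypersurface complements, Milnor fibers and
higher homotopy groups of arrangements. \emph{Ann. of Math. (2)}
\textbf{158} (2003), 473--507.

\bibitem[EK95]{EK}
A. Eskin and Y.~R. Katznelson, Singular symmetric matrices.
\emph{Duke Math. J.} \textbf{79} (1995), 515--547.

\bibitem[Har77]{Har}
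R. Hartshorne, \emph{Algebraic geometry}. Graduate Texts in Mathematics,
vol.~52. Springer, New York, 1977.

\bibitem[Kat93]{Kat}
Y.~R. Katznelson, Singular matrices and a uniform bound for congruence
groups of $\mathrm{SL}_n(\Z)$. \emph{Duke Math. J.} \textbf{69} (1993),
121--136.

\bibitem[KS94]{KS}
S.~V. Konyagin and T. Steger, On polynomial congruences.
\emph{Math. Notes} \textbf{55} (1994), 596--600.

\bibitem[OS26]{OS}
K. Ono and A. Swaminathan, On a conjecture of Browning and Sawin on
random hypersurfaces with sign coefficients. Preprint (2026),
arXiv:2609.18879.

\bibitem[Poo04]{Poo}
B. Poonen, Bertini theorems over finite fields. \emph{Ann. of Math. (2)}
\textbf{160} (2004), 1099--1127.

\bibitem[Sal23]{Sal}
P. Salberger, Counting rational points on projective varieties.
\emph{Proc. London Math. Soc. (3)} \textbf{126} (2023), 1092--1133.

\end{thebibliography}
\end{document}
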